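\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\1}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\avv}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
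\newcommand{\Tr}{\mathsf T}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Fluid boundary conditions for general wall laws]{Half-space problems and the Navier--Stokes boundary conditions for general gas--surface interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the incompressible Navier--Stokes--Fourier system, with its boundary conditions, from the hard-sphere Boltzmann equation in a smooth bounded domain with an arbitrary isotropic scattering law at the wall. The law may be singular or non-reciprocal, and may depend on the Knudsen number $\ep$ in any way. The result is global in time and holds for renormalized solutions with large data. The limit is a Leray solution whose friction and heat transfer coefficients are given by a linear half-space problem. In particular, the limit satisfies the no-slip condition, a Navier condition or the free-slip condition according as the mean square change of tangential velocity in one wall collision is much larger than, comparable to or much smaller than $\ep$. This answers a question of Golse for isotropic homogeneous walls.
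\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the boundary conditions that a fluid inherits from the interaction of gas molecules with a solid wall. We start from the Boltzmann equation for hard spheres in the incompressible scaling:
\begin{equation}\label{eq:B}
\begin{aligned}
\ep\partial_tF+v\cdot\nabla_xF&=\ep^{-1}Q(F,F),&& x\in\Omega,\ v\in\R^3,\\
(F/M)_-&=\cW_\ep (F/M)_+,&& x\in\partial\Omega .
\end{aligned}
\end{equation}
Here $\Omega\subset\R^3$ is smooth, bounded and connected, and $M$ is the Maxwellian of the wall. The operator $\cW_\ep$ turns the distribution of incident molecules into that of emitted ones. Precise assumptions are given in Section~\ref{sec:setting}.

Within a few mean free paths of the wall, \eqref{eq:B} is formally replaced by the linear half-space equation
\begin{equation}\label{eq:HS}
w_1\partial_\eta f+Lf=0,\qquad \eta>0,\ w\in\R^3 .
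\end{equation}
Its well-posedness goes back to \cite{BCN,CGS}. Li, Lu and Sun \cite{LLS} gave a unified theory and a convergent Galerkin method for such equations, with the aim of coupling kinetic and fluid models, and they treated general reflection laws in \cite{LLS2}. These works do not address whether the output of \eqref{eq:HS} is the boundary condition that the nonlinear equation selects.

In the absence of boundaries, the program of Bardos, Golse and Levermore \cite{BGL} to obtain Leray solutions from the renormalized solutions of DiPerna and Lions \cite{DL} was completed by Golse and Saint-Raymond \cite{GSR04,GSR09}. For solid walls, the large data results we know concern Maxwell's law, in which a fraction $\alpha$ of the molecules is re-emitted diffusely and the rest specularly. Masmoudi and Saint-Raymond \cite{MSR} showed in the Stokes regime that the limit of $\alpha/\ep$ decides between the Dirichlet and Navier conditions. The Navier--Stokes regime is treated in \cite{SR,JM}, and a formal analysis goes back to \cite{AIO}. Prescribed incoming data, a different boundary condition, are studied in \cite{JZ,OW}. Maxwell's law is special because its diffuse part has rank one and the rest is the identity. Golse \cite{Golse} asked for the Navier--Stokes limit with a general reflection kernel, and for the conditions on the kernel under which the limit slips.

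We have two goals. The first is to define friction coefficients by means of \eqref{eq:HS} for every isotropic wall law, and to estimate them uniformly. The second is to prove that they give the boundary conditions of the fluid limit of \eqref{eq:B}.

We now describe the results. The half-space problem attaches to each wall law two numbers $\lambda^u,\lambda^\theta\ge0$. Let $\Lambda_u,\Lambda_\theta\in[0,\infty]$ be the limits of $\lambda^u/(\sqrt{2\pi}\,\ep)$ and $\lambda^\theta/(\sqrt{2\pi}\,\ep)$. Theorem~\ref{thm:main} states that the fluctuations of renormalized solutions converge to a Leray solution with
\begin{equation}\label{eq:fluidBC}
u\cdot n=0,\qquad 2\mu\,(D(u)n)_{\rm tan}=\Lambda_u\,u,\qquad \kappa\,\partial_n\theta=\tfrac45\Lambda_\theta\,\theta\qquad\text{on }\partial\Omega .
\end{equation}
Here $n$ is the inward normal, and an infinite coefficient means a Dirichlet condition. By Proposition~\ref{prop:friction}, $\lambda^u$ and $\lambda^\theta$ are comparable, with universal constants, to the mean square changes of tangential velocity and of energy in a wall collision. This yields the criterion stated in the abstract. No continuity, compactness or reciprocity of $\cW_\ep$ is assumed, and $\Omega$ need not be convex. We do assume that the law is the same at all points of the wall, and that the wall is at rest at the reference temperature.

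The main difficulty is that the friction is a flux of size $\ep$, whereas a general wall creates a kinetic layer of size $\sqrt\ep$ with no regularity in velocity. Boundary layer expansions are therefore not available on a curved wall. Instead we average the solution along the wall and follow exact characteristics. This shows that the two averaged traces are related by the albedo operator of \eqref{eq:HS} up to $o(\sqrt\ep)$. A duality argument turns this into an error $o(\ep)$ in the flux. The same averages measure the entropy produced in the layer, which is needed for the energy inequality.

The interior limit has to be controlled up to the wall, so we include a proof of it. It borrows from \cite{GSR04,GSR09} the square root variables, the use of the gain term to obtain regularity in $v$, and the regularization by the resolvent of the transport operator. The treatment of acoustic waves follows the idea of Lions and Masmoudi \cite{LM}. The use of the Darroz\`es--Guiraud information \cite{DG} to control traces comes from \cite{Mis,MSR}.

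The paper is organized as follows. Section~\ref{sec:setting} contains the setting and the main theorem. Section~\ref{sec:half} solves the half-space problem. Section~\ref{sec:interior} treats the interior limit. Section~\ref{sec:layer} analyzes the boundary layer and completes the proof. Section~\ref{sec:examples} gives examples, and the appendix shows that the solutions we consider exist.

\section{Operators and Basic Setting}\label{sec:setting}

\subsection{Collision operator}
Let $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F=MG$. For $v,v_*\in\R^3$ and $\omega\in\mathbb S^2$, set $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. We write
\[
\cC\phi(v)=\iint\phi\,|(v-v_*)\cdot\omega|M_*\,dv_*\,d\omega,\quad
\av f=\int fM\,dv,\quad \avv\phi=\av{\cC\phi},\quad [f]=f'+f'_*-f-f_* .
\]
With $\Tr=\ep\partial_t+v\cdot\nabla_x$, the equation becomes $\Tr G=\ep^{-1}\cC(G'G_*'-GG_*)$. The linearized operator is
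\[
Lf=-\cC[f]=\nu f-Kf,\qquad \nu=\cC1\asymp1+|v|,\qquad \av{f\,Lg}=\tfrac14\avv{[f][g]} .
\]
We use the norms $\|f\|^2=\av{f^2}$, $\|f\|_\nu^2=\av{\nu f^2}$ and $\|f\|_{1/\nu}^2=\av{f^2/\nu}$. For a function of $(v,v_*,\omega)$ we set $\|\phi\|^2=\avv{\phi^2}$. Let $P$ be the orthogonal projection on $\Null L={\rm span}\{1,v,|v|^2\}$, and let $f^\perp=f-Pf$.

We need the following classical facts; see \cite{Grad} and \cite[Lemma 3]{Guo}. First, $\av{fLf}\asymp\|f^\perp\|_\nu^2$. Second, $K$ and $K_+f:=\cC(f_*+f'+f_*')$ are compact on $L^2(M)$, and
\begin{equation}\label{eq:Grad}
|K_+f|\ls M^{-1/2}\|f\|,\qquad K_+\varpi\ls\varpi,\qquad\text{where }\varpi=e^{|v|^2/100}.
\end{equation}
With $\mathsf A=v\otimes v-\frac13|v|^2I$ and $\mathsf B=\frac12(|v|^2-5)v$, the transport coefficients are $\mu=\frac1{10}\av{\mathsf A:L^{-1}\mathsf A}$ and $\kappa=\frac2{15}\av{\mathsf B\cdot L^{-1}\mathsf B}$.

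\subsection{Wall laws}
Let $\HH=\{w\in\R^3:w_1>0\}$, with the probability measure $d\sigma=\sqrt{2\pi}\,w_1M\,dw$. Set $w^-=w$ and $w^+=(-w_1,w_2,w_3)$. At $x\in\partial\Omega$ choose an orthogonal matrix $O(x)$ with $Oe_1=n$. The incident and emitted traces of $G$ are
\[
G_\pm(t,x,w)=G(t,x,O(x)w^\pm),\qquad w\in\HH .
\]
A \emph{wall law} is the distribution $\pi$ of a pair $(W,W')\in\HH\times\HH$ such that:
\begin{enumerate}
\item[(A1)] $W$ and $W'$ both have distribution $\sigma$;
\item[(A2)] $\pi$ is invariant when $O(2)$ acts simultaneously on the tangential components of $W$ and $W'$.
\end{enumerate}
Here $W$ is the mirror image of the incident velocity and $W'$ is the emitted velocity. The wall operator is $\cW f(w)=\E[f(W)\,|\,W'=w]$. Both $\cW$ and $\cW^*$ are contractions on every $L^p(\sigma)$. Assumption (A1) describes exactly the nonnegative scattering kernels that conserve mass and preserve $M$. By (A2) the boundary condition does not depend on the choice of $O$.

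Let $(\cdot,\cdot)_\sigma$ be the inner product of $L^2(\sigma)$. Let $\Pi$ be the orthogonal projection in this space on $\cN={\rm span}\{1,w_2,w_3,|w|^2\}$, and let $\Pi^\perp=I-\Pi$. An orthonormal basis of $\cN$ consists of $1$ and the three \emph{modes}
\[
\xi=w_2,\qquad \xi=w_3,\qquad \xi=\xi_\theta:=(|w|^2-4)/(2\sqrt2).
\]
The accommodation coefficient of a mode is
\[
\alpha^\xi=\tfrac12\E\big(\xi(W)-\xi(W')\big)^2=(\xi,\xi-\cW\xi)_\sigma .
\]

\subsection{Renormalized solutions}
Let $h(a|b)=a\log(a/b)-a+b$ and $h(a)=h(a|1)$. The entropy productions in the gas and at the wall are
\[
D(G)=\tfrac14\avv{(G'G'_*-GG_*)\log\tfrac{G'G_*'}{GG_*}},\qquad
\cI(G)=\E\,h\big(G_+(W)\,|\,G_-(W')\big).
\]
A \emph{solution} with initial value $G^0$ is a nonnegative $G\in C([0,\infty);L^1(M\,dv\,dx))$, with an a.e.\ finite trace, that has the following properties.
\begin{enumerate}
\item[(i)] For every $\beta\in C^1[0,\infty)$ with compactly supported derivative,
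\[
\Tr\beta(G)=\ep^{-1}\beta'(G)\,\cC(G'G_*'-GG_*),
\]
and Green's formula holds with traces $\beta(G_\pm)$ and initial value $\beta(G^0)$.
\item[(ii)] $G_-=\cW G_+$ almost everywhere.
\item[(iii)] For all $t>0$,
\end{enumerate}
\begin{equation}\label{eq:entropy}
\int_\Omega\av{h(G(t))}+\frac1{\ep^2}\int_0^t\!\!\int_\Omega D(G)+\frac1{\sqrt{2\pi}\,\ep}\int_0^t\!\!\int_{\partial\Omega}\cI(G)\le\int_\Omega\av{h(G^0)} .
\end{equation}
For Maxwell's law this is the usual notion \cite{Mis,MSR}. Solutions exist for every wall law and all data of finite entropy; see Appendix~\ref{app}.

\subsection{The half-space problem and the main result}
Let $\cS$ be the space of solutions $f\in L^2_{\rm loc}([0,\infty);L^2(\nu M))$ of \eqref{eq:HS} such that $\av{w_1f}=0$ and $\int_0^\infty\|f^\perp\|_\nu^2\,d\eta<\infty$. We write $f_\pm(w)=f(0,w^\pm)$. For each mode $\xi$ we look for $f\in\cS$ and $\lambda\in\R$ with
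\begin{equation}\label{eq:cell}
f_-=\cW f_++\lambda\xi,\qquad \Pi f_+=\xi .
\end{equation}
Thus $\lambda$ is the rate at which momentum or energy must be supplied at the wall to sustain a unit slip or a unit temperature jump. Section~\ref{sec:half} shows that \eqref{eq:cell} has a unique solution $(f^\xi,\lambda^\xi)$ and that $\lambda^\xi\asymp\alpha^\xi$. By (A2) the modes $w_2$ and $w_3$ give the same value $\lambda^u$. The value for $\xi_\theta$ is denoted by $\lambda^\theta$.

We write elements of $L^2(\Omega;\Null L)$ as
\[
g=\rho+u\cdot v+\tfrac12\theta(|v|^2-3),\qquad \zeta=\tilde\rho+\tilde u\cdot v+\tfrac12\tilde\theta(|v|^2-3),
\]
and set $(g,\zeta)=\int_\Omega\av{g\zeta}$. Let $\cH$ be the closed subspace on which $\Div u=0$, $u\cdot n=0$ and $\nabla(\rho+\theta)=0$. With $D(u)=\frac12(\nabla u+\nabla u^T)$ and the convention $\infty\cdot0=0$, define
\[
\cD(g,\zeta)=\int_\Omega\Big(2\mu D(u):D(\tilde u)+\tfrac52\kappa\nabla\theta\cdot\nabla\tilde\theta\Big)+\int_{\partial\Omega}\big(\Lambda_u\,u\cdot\tilde u+2\Lambda_\theta\,\theta\tilde\theta\big).
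\]

\begin{thm}[Fluid limit]\label{thm:main}
Let $\ep\to0$ along a sequence. Let $\pi_\ep$ be arbitrary wall laws, and let $G_\ep$ be corresponding solutions. Assume that
\[
\frac1{\ep^2}\int_\Omega\av{h(G^0_\ep)}\to H_0<\infty,\qquad \frac{G_\ep^0-1}\ep\rightharpoonup g^0\ \text{ in }L^1(M\,dv\,dx),
\]
\[
\frac{\lambda^u(\pi_\ep)}{\sqrt{2\pi}\,\ep}\to\Lambda_u\in[0,\infty],\qquad\frac{\lambda^\theta(\pi_\ep)}{\sqrt{2\pi}\,\ep}\to\Lambda_\theta\in[0,\infty].
\]
Then along a subsequence $(G_\ep-1)/\ep\rightharpoonup g$ weakly in $L^1((0,T)\times\Omega\times\R^3;(1+|v|^2)M)$ for every $T$. The limit has the following properties.

\noindent{\rm(a)} The function $g$ is weakly continuous in time with values in $\cH$, and $g(0)$ is the orthogonal projection of $g^0$ on $\cH$. Moreover $u,\theta\in L^2_{\rm loc}([0,\infty);H^1(\Omega))$. On $\partial\Omega$ we have $u=0$ if $\Lambda_u=\infty$, and $\theta=0$ if $\Lambda_\theta=\infty$.

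\noindent{\rm(b)} Let $\zeta$ be smooth up to the boundary, $\cH$-valued and compactly supported in $t>0$, and let it satisfy the Dirichlet conditions in {\rm(a)}. Then
\begin{equation}\label{eq:weak}
\int_0^\infty\big(\cD(g,\zeta)-(g,\partial_t\zeta)\big)dt=\int_0^\infty\!\!\int_\Omega\big(u\otimes u:\nabla\tilde u+\tfrac52\theta u\cdot\nabla\tilde\theta\big).
\end{equation}

\noindent{\rm(c)} For all $t>0$, $\ \frac12(g(t),g(t))+\int_0^t\cD(g,g)\le H_0$.
\end{thm}

\begin{rmk}
All the convergence hypotheses hold along a subsequence as soon as the initial entropy is $O(\ep^2)$. Identity \eqref{eq:weak} is the weak form of
\[
\partial_tu+u\cdot\nabla u+\nabla q=\mu\Delta u,\qquad \partial_t(\theta-\tfrac25p)+u\cdot\nabla\theta=\kappa\Delta\theta,
\]
with the boundary conditions \eqref{eq:fluidBC}. The background pressure $p(t)=\rho+\theta$ is fixed by the conservation of $\int_\Omega\rho$. For well-prepared data, that is $H_0=\frac12(g(0),g(0))$, part (c) is Leray's energy inequality. Since $\lambda^\xi\asymp\alpha^\xi$, a coefficient $\Lambda$ is infinite if and only if $\alpha^\xi/\ep\to\infty$, and it vanishes if and only if $\alpha^\xi/\ep\to0$.
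\end{rmk}

\section{Well-posedness of the Half-space Problem}\label{sec:half}

We first treat prescribed incoming data, and then solve \eqref{eq:cell} by a Neumann series.

\subsection{The albedo operator}
Let $\cX=L^2((1+\eta)^{-3}d\eta;L^2(M))$ and define
\[
\cT_\pm f(w)=\int_0^\infty e^{-\nu\eta/w_1}\,Kf(\eta,w^\pm)\,\frac{d\eta}{w_1},\qquad w\in\HH .
\]
The operators $\cT_\pm:\cX\to L^2(\sigma)$ are compact. Indeed, $\int_0^\infty e^{-2\nu\eta/w_1}(1+\eta)^3w_1^{-2}d\eta\ls1/w_1$. So the same formula with any bounded operator in place of $K$ defines a bounded map, which is Hilbert--Schmidt if that operator has finite rank. Note also that $\cT_\pm m=m$ for $m\in\cN$.

\begin{lem}\label{lem:albedo}
Every $f_-\in L^2(\sigma)$ is the incoming trace of a unique $f\in\cS$. The albedo operator $\cR:f_-\mapsto f_+$ is compact and commutes with $O(2)$. It is the identity on $\cN$, and it maps $\cN^\perp$ to itself with norm $\varrho<1$. Moreover,
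\begin{equation}\label{eq:hsenergy}
\|f_-\|_\sigma^2-\|f_+\|_\sigma^2=2\sqrt{2\pi}\int_0^\infty\av{fLf}\,d\eta .
\end{equation}
\end{lem}

\begin{proof}
Let $f\in\cS$ and $e^2=\int_0^\infty\|f^\perp\|_\nu^2$. Since $\av{w_1f}=0$, we have $Pf\in\cN$. Define $m\in\cN$ by $\av{w_1^2\phi\,m}=\av{w_1^2\phi f}|_{\eta=0}$ for all $\phi\in\cN$. From $\partial_\eta\av{w_1^2\phi f}=-\av{w_1\phi Lf}$ we get
\[
\|f(\eta)-m\|_\nu\ls\|f^\perp(\eta)\|_\nu+\eta^{1/2}e .
\]
Integrating $|w_1|\partial_\eta\big((1-\eta)(f-m)^2\big)$ over $0<\eta<1$ then gives $\|f_\pm-m\|_\sigma\ls e$.

For $\phi\in\cN$, the flux $\av{w_1\phi f}=\av{w_1\phi f^\perp}$ is constant and square integrable, so it vanishes. Hence $\Pi f_+=\Pi f_-$, and $\av{w_1f^2}=\av{w_1(f^\perp)^2}$ is integrable. Integrating $\partial_\eta\av{w_1f^2}=-2\av{fLf}$ proves \eqref{eq:hsenergy}. It follows that
\[
\|f\|_\cX+e\ls\|f_-\|_\sigma,\qquad \|\Pi^\perp f_-\|_\sigma^2\ls\|f_-\|_\sigma^2-\|f_+\|_\sigma^2 .
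\]
These estimates give uniqueness and $\varrho<1$.

For smooth compactly supported data, \cite{BCN} provides a solution with zero mass flux such that $f-f_\infty\in L^2(d\eta;L^2(\nu M))$ for some $f_\infty\in\Null L$. The estimates above extend existence to all of $L^2(\sigma)$. Integration along characteristics gives $f_+=\cT_+f$, so $\cR$ is compact. The remaining claims follow from uniqueness.
\end{proof}

\subsection{The friction coefficients}
For pairs $U=(U_+,U_-)$ in $L^2(\sigma)^2$, define the nonnegative symmetric form
\[
\cQ(U,V)=\E\big[(U_+(W)-U_-(W'))(V_+(W)-V_-(W'))\big]+(U_-,V_-)_\sigma-(\cR U_-,\cR V_-)_\sigma .
\]

\begin{prop}[Friction]\label{prop:friction}
For each wall law and each mode $\xi$, problem \eqref{eq:cell} has a unique solution $(f^\xi,\lambda^\xi)$. There are constants $c,C>0$, independent of the law, such that
\begin{equation}\label{eq:compare}
c\,\alpha^\xi\le\lambda^\xi\le C\alpha^\xi,\qquad|\lambda^\xi-\alpha^\xi|\le\frac{\varrho}{1-\varrho}\|\Pi^\perp\cW\xi\|_\sigma\|\Pi^\perp\cW^*\xi\|_\sigma .
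\end{equation}
We have $\|\Pi^\perp f^\xi_-\|_\sigma^2\le C\alpha^\xi$. Furthermore, there is $\Phi\in\cN^\perp$ with $\|\Phi\|_\sigma^2\le C\alpha^\xi$ such that, for every pair $U$,
\begin{align}
(\xi,U_+-U_-)_\sigma&=\lambda^\xi(\xi,U_+)_\sigma-(\Phi,U_+-\cR U_-)_\sigma-(\xi+\cR^*\Phi,U_--\cW U_+)_\sigma,\label{eq:dual}\\
\cQ(U,f^\xi)&=\lambda^\xi(\xi,U_-)_\sigma+(f_+^\xi,U_+-\cR U_-)_\sigma+(f_-^\xi,U_--\cW U_+)_\sigma .\label{eq:Q}
\end{align}
In particular $\cQ(f^{\xi'},f^\xi)=2\lambda^\xi(\xi,\xi')_\sigma$ for any two modes.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:albedo}, problem \eqref{eq:cell} is equivalent to
\[
f_+=\xi+\cR\Pi^\perp\cW f_+,\qquad \Pi\cW f_+=(1-\lambda)\xi .
\]
The first equation has a unique solution because $\|\cR\Pi^\perp\|=\varrho<1$. This solution has mean zero and the symmetries of $\xi$. So $\Pi\cW f_+$ is a multiple of $\xi$, and the second equation defines $\lambda$.

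We have
\[
\lambda=\alpha^\xi-(\Pi^\perp\cW^*\xi,\Pi^\perp f_+)_\sigma,\qquad \|\Pi^\perp f_+\|_\sigma\le\frac\varrho{1-\varrho}\|\Pi^\perp\cW\xi\|_\sigma .
\]
By Jensen's inequality, $\|\cW\xi-\xi\|_\sigma^2$ and $\|\cW^*\xi-\xi\|_\sigma^2$ are at most $2\alpha^\xi$. This proves the upper bounds.

Identity \eqref{eq:Q} follows by expanding $\cQ$ and using \eqref{eq:cell}. Taking $U=f^{\xi'}$ gives the last assertion, and hence
\[
2\lambda\ge\E(f_+(W)-f_-(W'))^2+(1-\varrho^2)\|\Pi^\perp f_-\|_\sigma^2\gtrsim\E(\xi(W)-\xi(W'))^2 .
\]

Finally, let $\Phi$ solve $\Phi=\Pi^\perp\cW^*(\xi+\cR^*\Phi)$. Then $\|\Phi\|_\sigma^2\ls\alpha^\xi$. By symmetry, $\cW^*(\xi+\cR^*\Phi)=(1-\lambda')\xi+\Phi$ for some number $\lambda'$. This gives \eqref{eq:dual} with $\lambda'$ in place of $\lambda^\xi$. The choice $U=f^\xi$ shows that $\lambda'=\lambda^\xi$.
\end{proof}

\section{Interior Estimates and Compactness}\label{sec:interior}

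From now on we work under the hypotheses of Theorem~\ref{thm:main} and usually omit the index $\ep$. We fix $T>0$, $\delta\in(0,1]$ and $a=1/100$. Implicit constants may depend on $T$ and $\delta$, but not on $\ep$ or on the wall laws. The symbol $\iint$ denotes integration over $(0,T)\times\Omega$. Let $d(x)$ be the distance to $\partial\Omega$. We extend $n$ as a measurable unit field equal to $\nabla d$ in a collar of the boundary.

\subsection{Pointwise bounds}
Choose $\beta\in C^2$ with $\beta(z)=z-1$ on $[0,1+\delta/2]$, $0\le\beta'\le1$, and $\beta'=0$ on $[1+\delta,\infty)$. Set
\[
y=\frac{\beta(G)}\ep,\qquad r=\frac{\sqrt G-1}\ep,\qquad j=\frac{\sqrt{G'G_*'}-\sqrt{GG_*}}{\ep^2},\qquad A=\av{(v\cdot n)^2e^{-|v|^2}|y|}.
\]
Then $\ep|y|\asymp\min(\ep|r|,1)$, $\ep^2r^2\le h(G)$ and $\ep^4\|j\|^2\le D(G)$. The formula $h(b|c)=\int_c^b(b-z)z^{-1}dz$ gives
\begin{equation}\label{eq:hineq}
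(\beta(b)-\beta(c))^2\le2(1+\delta)h(b|c),\qquad|\beta(b)-\beta(c)-\beta'(c)(b-c)|\le\sup|z\beta''|\,h(b|c).
\end{equation}
Using \eqref{eq:entropy} and the boundary condition $\E[G_+(W)-G_-(W')\,|\,W']=0$, we obtain
\begin{gather}
\sup_t\int_\Omega\big(\ep^{-2}\av{h(G)}+\|r\|^2+\|y\|^2\big)+\iint\|j\|^2\ls1,\label{eq:apriori}\\
\int_0^T\!\!\int_{\partial\Omega}\E\big(y_+(W)-y_-(W')\big)^2\ls\ep,\qquad\int_0^T\!\!\int_{\partial\Omega}\|y_--\cW y_+\|_{L^1(\sigma)}\ls\ep^2 .\label{eq:wall}
\end{gather}
The renormalized equation reads
\begin{equation}\label{eq:Ty}
\Tr y=2\cC\big(j(1+\ep z)\big),\qquad z=\tfrac12\beta'(G)\ep j+z_1,\qquad z_1=\frac{\beta'(G)\sqrt G-1}\ep+\beta'(G)\sqrt G\,r_*,
\end{equation}
and $|z_1|\ls|y|+|r_*|$.

Define $R$ by $[y]/\ep=2j+R$, and let $\mathsf y=|y|+|y_*|+|y'|+|y_*'|$. Where all four values of $G$ are at most $1+\delta/2$, we have $y=2r+\ep r^2$ and $|r|\le|y|$. Elsewhere $\ep\mathsf y\ge\delta/2$. Therefore
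\begin{equation}\label{eq:R}
R=[r^2]-2(r'r_*'-rr_*)\ \text{ on the first set},\qquad|R|\ls\mathsf y^2+\ep\mathsf y|j|\ \text{ everywhere}.
\end{equation}
We call a function $N$ a \emph{remainder} if $N=N_1+N_2$ with
\[
\|N_1\|_{1/\nu}\ls A^2+\ep\|j\|\|r\|_\nu,\qquad\av{|N_2|}\ls\ep^2\|j\|^2 .
\]

\begin{lem}\label{lem:pointwise}
{\rm(a)} There is $J\ge0$ with $\|J\|_\nu\ls\|j\|$ such that $|y|\ls\min(\ep J,\ep^{-1})+\varpi A$.

\noindent{\rm(b)} We have $\|R\|\ls\|j\|+A^2$, $\ \|y^\perp\|_\nu\ls\ep(\|j\|+A^2)$, and $\iint\av{\varpi^{10}y^2+|v|^2r^2}\ls1$.

\noindent{\rm(c)} We have $\ep\Tr y=-Ly+\ep N=2\ep\cC j+\ep N'$, where $N$ and $N'$ are remainders.

\noindent{\rm(d)} For almost every small $d_1>0$, $\ \int_0^T\int_{\{d=d_1\}}A^2\ls1$, uniformly in $d_1$.
\end{lem}

\begin{proof}
(a) We claim that $|y|\ls\ep|j|+|y_*|+|y'|+|y_*'|$. Since $\ep|y|\le1$, this is clear if one of the last three terms is at least $\delta/(2\ep)$. Otherwise $G_*,G',G'_*\in[\frac12,\frac32]$, and the claim follows from
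\[
r\sqrt{G_*}=r'\sqrt{G_*'}+r_*'-r_*-\ep j .
\]
Applying $\nu^{-1}\cC$ gives
\[
|y|\le C_0\big(\ep J_0+\nu^{-1}K_+|y|\big),\qquad J_0=\nu^{-1}\cC|j|,\qquad\|J_0\|_\nu\le\|j\| .
\]
The operator $\nu^{-1}K_+$ is compact on $L^2(\nu M)$. A bounded sequence $f_k\ge0$ with $\av{(v\cdot n)^2e^{-|v|^2}f_k}\to0$ tends weakly to zero. Hence $C_0\|\nu^{-1}K_+|y|\|_\nu\le\frac12\|y\|_\nu+CA$, where $C$ does not depend on $n$ by rotation invariance. Thus $\|y\|_\nu\ls\ep\|j\|+A$.

By \eqref{eq:Grad}, for large $R_0$ the positive operator $S=C_0\1_{|v|>R_0}\nu^{-1}K_+$ has norm at most $1/2$ on both $L^2(\nu M)$ and $\varpi L^\infty$. Also $|y|\le C_0\ep J_0+C\|y\|\varpi+S|y|$. Applying the positive operator $(I-S)^{-1}$ proves (a), with $J=(I-S)^{-1}J_0+\varpi\|j\|$.

(b) Part (a) gives
\begin{equation}\label{eq:y2}
y^2\ls\min(\ep^2J^2,\ \ep J^{3/2},\ J)+\varpi^2A^2 .
\end{equation}
The third alternative and \eqref{eq:R} bound $\|R\|$. The spectral gap then bounds $y^\perp$. The second alternative gives $\av{\varpi^{10}y^2}\ls\ep\|j\|^{3/2}+A^2$. Where $G>1+\delta/2$, we have $\ep^2r^2\le G$, $1\ls\ep^2y^2$ and $G|v|^2/10\le h(G)+\varpi^{10}$. So $|v|^2r^2\ls\ep^{-2}h(G)+\varpi^{10}y^2$ everywhere.

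(c) Here $N'=2\ep\cC(jz)$ and $N=N'-\cC R$. Both are bounded by a multiple of $\cC(\mathsf y^2+\ep^2j^2+\ep|j||r_*|)$. Use the first alternative in \eqref{eq:y2} and the bound $\cC r_*^2\ls\nu\|r\|_\nu^2$.

(d) Apply Green's formula to $y^2$ with the test function $\phi(d)(v\cdot n)e^{-|v|^2}$. Here $\phi$ approximates the product of $\1_{d>d_1}$ and a fixed cutoff to the collar. Since $|y\Tr y|\ls\cC(|j||y|+|j||r_*|+\ep j^2)$, all volume terms are bounded. The surface term is $\int_0^T\int_{\{d=d_1\}}\av{(v\cdot n)^2e^{-|v|^2}y^2}$, which controls $A^2$.
\end{proof}

\subsection{Compactness}

\begin{lem}\label{lem:compact}
{\rm(a)} For each $\gamma>0$ and all small $\ep$, $Py$ lies within distance $\gamma$ in $L^2_{t,x}$ of a fixed bounded subset of $L^2(0,T;H^{1/2}(\Omega))$.

\noindent{\rm(b)} The family $\varpi^{10}y^2$ is equi-integrable for $M\,dv\,dx\,dt$, and
\[
\iint\av{\varpi^{10}(y^\perp)^2}+\iint\|r-\tfrac12y\|_\nu^2\to0 .
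\]
\end{lem}

\begin{proof}
Let $b$ be $y$ or $\sqrt{1+y^2}$, multiplied by a smooth interior cutoff in $(t,x)$ and by $\1_{|v|\le R_0}$. By \eqref{eq:Ty}, $\Tr b=S_2+\ep S_1$ with $S_2$ bounded in $L^2$ and $S_1$ bounded in $L^1$. Also $|b|\ls1/\ep$.

For $0<\tau<1$ put $b_\tau=(1+\tau\Tr)^{-1}b$. This is an average of translates of $b$, and $b-b_\tau=\tau(1+\tau\Tr)^{-1}\Tr b$. Hence
\[
\|b-b_\tau\|_{L^2}^2\le\tau\|S_2\|_{L^2}\|b-b_\tau\|_{L^2}+2\tau\ep\|S_1\|_{L^1}\|b\|_{L^\infty},
\]
so that $\|b-b_\tau\|_{L^2}^2\ls\tau$.

For fixed $\tau$, both $b_\tau$ and $\Tr b_\tau$ are bounded in $L^2$. The averaging lemma \cite{GLPS} then bounds the velocity averages of $b_\tau$ in $L^2_tH^{1/2}_x$, uniformly in $\ep$. These averages are also bounded in $L^\infty_tL^2_x$, hence in $L^{8/3}_{t,x}$. The cutoffs change velocity averages by a small amount in $L^2_{t,x}$, because of \eqref{eq:apriori} and because $\iint_{d<d_1}\|y\|^2\ls d_1+\ep^2$ by Lemma~\ref{lem:pointwise}. This proves (a), and it shows that $A^2$ is equi-integrable.

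By \eqref{eq:y2}, $\varpi^{10}y^2$ is equi-integrable too. Since $y^\perp\to0$ in measure by Lemma~\ref{lem:pointwise}(b), the first limit follows.

Where $G\le1+\delta/2$, we have $|r-y/2|\le\ep y^2$ and $\ep|y|\le1$, so this part tends to zero in $L^2$. The complement has measure $O(\ep^2)$, and there $r^2\ls ky^2+\ep^{-2}h(G)/\log k$ for every $k\ge10$. Thus $r-y/2\to0$ in $L^2(M)$. The weight $\nu$ is recovered by interpolation with Lemma~\ref{lem:pointwise}(b).
\end{proof}

\subsection{Moment equations}
Pass to a subsequence along which $y\rightharpoonup g$ and $j\rightharpoonup\bar j$ in $L^2$. Then $g=Pg$. Since $(G-1)/\ep=2r+\ep r^2$, the convergence stated in Theorem~\ref{thm:main} holds, and $g$ does not depend on $\delta$.

By \eqref{eq:Ty}, $v\cdot\nabla g=2\cC\bar j$. The right side is square integrable and orthogonal to $\Null L$. Hence $\Div u=0$ and $\nabla(\rho+\theta)=0$, and Korn's inequality gives $u,\theta\in L^2_tH^1_x$. For $\Xi=L^{-1}(v\cdot\nabla g)$ we have $\avv{\bar j[\Xi]}=-2\av{\Xi\,v\cdot\nabla g}$. Expanding $\|\bar j+\frac12[\Xi]\|^2\ge0$ therefore yields
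\begin{equation}\label{eq:bulk}
\|\bar j\|^2\ge\av{\Xi\,v\cdot\nabla g}=2\mu|D(u)|^2+\tfrac52\kappa|\nabla\theta|^2 .
\end{equation}

\begin{lem}\label{lem:moments}
{\rm(a)} Let $\zeta$ be smooth with values in $\Null L$ and $\tilde u\cdot n=0$ on $\partial\Omega$. Put $\zeta_\ep=\zeta\1_{|v|\le\ep^{-a}}$. Then, in $L^1(0,T)$,
\begin{equation}\label{eq:moment}
\frac d{dt}(y,\zeta_\ep)=(y,\partial_t\zeta)+\frac1\ep(y,v\cdot\nabla\zeta)-\frac1{\sqrt{2\pi}\,\ep}\int_{\partial\Omega}(\zeta,y_+-y_-)_\sigma+o(1).
\end{equation}
{\rm(b)} The limit $g$ takes values in $\cH$. For fixed $\zeta\in\cH$, $(y(t),\zeta)\to(g(t),\zeta)$ uniformly on $[0,T]$, and $(g(0),\zeta)=(g^0,\zeta)$.

\noindent{\rm(c)} If $\zeta$ is smooth, $\cH$-valued and compactly supported in $0<t<T$, then
\[
\frac1\ep\iint\av{y\,v\cdot\nabla\zeta}\to\iint\Big(u\otimes u:\nabla\tilde u+\tfrac52\theta u\cdot\nabla\tilde\theta-2\mu D(u):D(\tilde u)-\tfrac52\kappa\nabla\theta\cdot\nabla\tilde\theta\Big).
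\]
\end{lem}

\begin{proof}
(a) The velocity truncation changes the linear terms by less than any power of $\ep$. It remains to treat the conservation defect
\[
\ep^{-1}\av{\zeta_\ep\Tr y}=-\tfrac1{2\ep}\avv{j[\zeta_\ep]}+\ep\avv{\zeta_\ep\beta'(G)j^2}+2\avv{\zeta_\ep jz_1}.
\]
The first two terms tend to zero in $L^1_{t,x}$. By Lemma~\ref{lem:compact}, $\zeta_\ep z_1-\frac12\zeta\,(Py+(Py)_*)\to0$ in $L^2$. Finally $\avv{\zeta j\,(Py+(Py)_*)}=0$. Indeed, $(\zeta+\zeta_*)(Py+(Py)_*)$ is unchanged by a collision, while $j$ changes sign.

(b) Let $\mathcal V$ be the space of smooth time-independent $\zeta$ for which $\tilde u$ and $\tilde\theta$ have compact support in $\Omega$. For $\zeta\in\mathcal V$, the boundary term in \eqref{eq:moment} is $O(\ep)$ by \eqref{eq:wall}. Taking $\zeta=\tilde\rho(x)$ and multiplying by $\ep$ shows that $u\cdot n=0$.

If $\zeta\in\mathcal V\cap\cH$, then $v\cdot\nabla\zeta=\mathsf A:\nabla\tilde u+\mathsf B\cdot\nabla\tilde\theta$ is orthogonal to $\Null L$. So $\ep^{-1}(y,v\cdot\nabla\zeta)$ is bounded in $L^2(0,T)$ by Lemma~\ref{lem:pointwise}(b). The space $\mathcal V\cap\cH$ is dense in $\cH$, and $y(0)\rightharpoonup g^0$. The Arzel\`a--Ascoli theorem now gives (b).

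(c) With $\Xi=L^{-1}(v\cdot\nabla\zeta)$, we have $\ep^{-1}\av{y\,v\cdot\nabla\zeta}=\frac14\avv{[\Xi](2j+R)}$. The part containing $j$ converges weakly to $-\av{\Xi\,v\cdot\nabla g}$, which gives the two diffusion terms.

For $f\in\Null L$ one has $[f^2]=-2(f'f_*'-ff_*)$. So \eqref{eq:R} and Lemma~\ref{lem:compact} show that $R-\frac12[(Py)^2]\to0$ in $L^1$. This difference is also bounded in $L^1_{t,x}$ with values in $L^2$, so it may be tested against $[\Xi]$ by density. It remains to pass to the limit in $\int_0^T\mathfrak n(Py)\,dt$, where
\[
\mathfrak n(g)=\tfrac12\int_\Omega\av{g^2\,v\cdot\nabla\zeta}=\int_\Omega\big(u\otimes u:\nabla\tilde u+\tfrac52\theta u\cdot\nabla\tilde\theta\big).
\]

The orthogonal complement of $\cH$ in $L^2(\Omega;\Null L)$ consists of the functions $V=\frac15p|v|^2+v\cdot\nabla\Psi$ with $\int_\Omega p=0$. Let $V_\ep$ be the component of $Py$ for which $p$ and $\Psi$ lie in the span of the first $k$ nonconstant Neumann eigenfunctions. By (b) and Lemma~\ref{lem:compact}(a), $\limsup_\ep\|Py-g-V_\ep\|_{L^2}$ tends to zero as $k\to\infty$. Also $V_\ep\rightharpoonup0$. It therefore suffices to show that $\int\mathfrak n(V_\ep)\,dt\to0$ for fixed $k$.

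Let $\cA=P(v\cdot\nabla)$ be the acoustic operator, which is skew-adjoint with the boundary condition $u\cdot n=0$. For $\zeta'\in\mathcal V$ and bounded $s$, \eqref{eq:moment} gives
\[
(Py(t+\ep s)-Py(t),\zeta')=\int_0^s(Py(t+\ep s'),\cA\zeta')\,ds'+o(1)\quad\text{in }L^1(dt).
\]
The space $\mathcal V$ is a core for $\cA$, because compactly supported fields are dense in $H_0(\Div)$. So the relation extends to eigenfunctions of $\cA$. By Gronwall's lemma, $V_\ep(t+\ep s)=e^{-s\cA}V_\ep(t)+o(1)$ in $L^1(dt)$. Hence, for every fixed $s_0$,
\[
\int\mathfrak n(V_\ep)\,dt=\int\frac1{s_0}\int_0^{s_0}\mathfrak n(e^{-s\cA}V_\ep)\,ds\,dt+o(1).
\]
Along the flow $e^{-s\cA}$ we have $\partial_s\nabla\Psi=-\nabla p$ and $\partial_sp=-\frac53\Delta\Psi$. Using $\Div\tilde u=0$ and $\tilde u\cdot n=\partial_n\Psi=0$, integration by parts gives
\[
\mathfrak n(V)=\int_\Omega\big(\nabla\Psi\otimes\nabla\Psi:\nabla\tilde u+p\nabla\Psi\cdot\nabla\tilde\theta\big)=\partial_s\int_\Omega\Big(\tfrac35p\,\nabla\Psi\cdot\tilde u+\big(\tfrac12|\nabla\Psi|^2+\tfrac3{10}p^2\big)\tilde\theta\Big).
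\]
The average over $s$ is thus $O(1/s_0)$. We let $s_0\to\infty$.
\end{proof}

\section{The Boundary Layer and Proof of the Main Result}\label{sec:layer}

Fix a patch $\Sigma\subset\partial\Omega$ carrying a smooth frame $O$, and a function $\chi\in C_c^1((0,T)\times\Sigma)$. A point near the wall is written $x'+\ep\eta\,n(x')$ with $x'\in\partial\Omega$. For functions $Z(t,x,v)$ and $b(t,x)$, set
\[
\bar Z(\eta,w)=\int_0^T\!\!\int_\Sigma\chi(t,x')\,Z(t,x'+\ep\eta n,O(x')w),\qquad b^\sharp(\eta)=\int_0^T\!\!\int_{\{d=\ep\eta\}}|b| .
\]
By Lemma~\ref{lem:pointwise}(d) and \eqref{eq:apriori}, in the collar we have
\begin{equation}\label{eq:sharp}
A^\sharp+(A^2)^\sharp\ls1,\qquad\int(\|j\|^\sharp)^2\,d\eta\ls\ep^{-1}.
\end{equation}
Put $Y=\bar y$, and let $Y_\pm(w)=Y(0,w^\pm)$ be the averaged traces. Let
\[
m(w)=\int_0^T\!\!\int_\Sigma\chi\,g(t,x',O(x')w).
\]
Since $u\cdot n=0$, we have $m\in\cN$. Finally, let $\Omega_\ep=\{d<\ep^{1-3a}\}$.

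\subsection{The averaged profile}

\begin{lem}\label{lem:profile}
There are $m_\ep\in\cN$ with $m_\ep\to m$ such that
\[
f_\ep=\ep^{-1/2}(Y-m_\ep)\1_{\eta<\ep^{-3a}}
\]
is bounded in $\cX$. Every weak limit $f$ of $f_\ep$ belongs to $\cS$. Along the same subsequence, the average of $\ep^{1/2}j$ in the frame $O$ tends weakly to $\frac12[f]$.
\end{lem}

\begin{proof}
Let $\psi(w)$ be bounded with bounded gradient. In Green's formula for $y$, use the test function $\chi(t,x')\psi(O(x')^Tv)\phi(\eta)$ divided by the Jacobian of the normal coordinates. This gives
\begin{equation}\label{eq:avg}
\partial_\eta\av{w_1\psi Y}=\av{\psi\,\overline{\ep\Tr y}}+O\big(\ep\|y\|^\sharp\big),
\end{equation}
and the value of $\av{w_1\psi Y}$ at $\eta=0$ is given by the traces. By \eqref{eq:Ty} and \eqref{eq:sharp},
\[
\big|\av{w_1\psi Y}(\eta)-\av{w_1\psi Y}(0)\big|\ls(\ep\eta)^{1/2}+\ep .
\]
For $\psi=1$ we have $\av{\Tr y}=2\ep\avv{jz}$. Together with \eqref{eq:wall}, this gives the better bound $\av{w_1Y}=O(\ep(1+\eta))$.

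Define $m_\ep\in\cN$ by $\av{w_1\psi m_\ep}=\av{w_1\psi Y}(0)$ for all $\psi\in w_1e^{-|w|^2}\cN$. Lemma~\ref{lem:pointwise}(b) now shows that, throughout the collar,
\[
\|Y^\perp(\eta)\|_\nu\ls\ep\|j\|^\sharp+\ep,\qquad\|Y(\eta)-m_\ep\|_\nu\ls\ep\|j\|^\sharp+\ep+(\ep\eta)^{1/2}.
\]
So $f_\ep$ is bounded in $\cX$, and its weak limits satisfy $\int\|f^\perp\|_\nu^2<\infty$ and $\av{w_1f}=0$. Average the second bound over $0<\eta<d_1/\ep$, and let first $\ep$ and then $d_1$ tend to zero. Since $g\in L^2_tH^1_x$, we obtain $m_\ep\to m$.

On a bounded interval of $\eta$, the remainder in Lemma~\ref{lem:pointwise}(c) contributes $O(\ep)$ to \eqref{eq:avg} in $L^1(d\eta)$. After division by $\ep^{1/2}$ we see that $f$ solves \eqref{eq:HS}. Likewise the average of $R$ is locally bounded in $L^1$, so the last assertion follows from $[y]=2\ep j+\ep R$.
\end{proof}

\subsection{The averaged traces}
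The traces have no regularity in $w$, so \eqref{eq:avg} controls them only weakly. To get strong information we follow straight lines. Let
\[
\HH_\ep=\{w_1\ge\ep^{3/4},\ |w|\le\ep^{-a}\},\qquad X_\pm=x\mp\ep s\,O(x)w^\pm,\qquad x\in\Sigma,\quad0\le s\le\ep^{-a}.
\]
For $w\in\HH_\ep$ define
\begin{align*}
\cB_\pm Z(w)&=\int_0^T\!\!\int_\Sigma\chi(t,x)\int_0^{\ep^{-a}}e^{-\nu(w)s}Z(t,X_\pm,O(x)w^\pm)\,ds,\\
\cB^0_\pm Z(w)&=\int_0^{\ep^{-3a}}e^{-\nu\eta/w_1}\bar Z(\eta,w^\pm)\frac{d\eta}{w_1}.
\end{align*}
Both are set to zero outside $\HH_\ep$.

\begin{lem}\label{lem:beam}
{\rm(a)} For $\cB=\cB_\pm$ and $\cB=\cB^0_\pm$,
\[
\|\cB Z\|_{L^1(\sigma)}\ls\frac1\ep\iint_{\Omega_\ep}\av{|Z|},\qquad\|\cB Z\|_\sigma^2\ls\frac1\ep\iint_{\Omega_\ep}\|Z\|_{1/\nu}^2,\qquad\|\cB Z\|_\sigma\ls\ep^{-11/8}\iint_{\Omega_\ep}\|Z\| .
\]
{\rm(b)} If $\ep^{-1}\iint_{\Omega_\ep}\|Z_\ep\|^2$ is bounded, then $\|(\cB_\pm-\cB^0_\pm)KZ_\ep\|_\sigma\to0$.

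\noindent{\rm(c)} We have $\|(\cB_\pm-\cB^0_\pm)Ky\|_\sigma=o(\ep^{1/2})$.
\end{lem}

\begin{proof}
Put $\gamma=\ep^{1-5a}/w_1$, so that $\gamma\le\ep^{1/5}$ on $\HH_\ep$. Write $X_\pm=x'+\ep\eta\,n(x')$. Taylor's formula gives
\[
|x-x'|\ls\ep^{1-2a},\qquad\eta=sw_1\big(1+O(\ep^{1-3a}/w_1)\big).
\]
Thus the segments stay in $\Omega_\ep$, and $e^{-\nu s}=e^{-\nu\eta/w_1}(1+O(\gamma))$.

The map $(x,s,w)\mapsto(X_\pm,v)$, with $v=O(x)w^\pm$, is injective because $x$ is the first point at which the line meets the wall. Its Jacobian is exactly $\ep w_1$.

For fixed $w$, the map $(x,s)\mapsto X_\pm$ has Jacobian $\ep w_1(1+O(\gamma))$. It is also injective. Indeed, for each $s$ its image is a graph over the wall, and these graphs increase with $s$. Comparing the two Jacobians, we see that for fixed $X_\pm$ the injective map $w\mapsto v$ has Jacobian $1+O(\gamma)$. Note that $|v|=|w|$.

(a) The first two bounds follow from the first change of variables and the Cauchy--Schwarz inequality. For the third, change variables at fixed $w$ and use Minkowski's inequality together with $w_1^{-1/2}\le\ep^{-3/8}$. The same arguments apply to $\cB_\pm^0$.

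(b) Let $Z=b(t,x)e(v)$, where $e$ and $\nabla e$ grow at most polynomially. Change variables at fixed $w$. Then $\cB_\pm Z$ and $\cB_\pm^0Z$ become integrals of $b$ against kernels whose factors differ by $O(\gamma)$. The regions of integration differ only where $\eta/w_1\ge\ep^{-a}/2$. Hence, for some $k$,
\begin{equation}\label{eq:beamerr}
|(\cB_\pm-\cB^0_\pm)Z|\ls\gamma\,(1+|w|)^k\int_0^{\ep^{-3a}}e^{-\nu\eta/(2w_1)}\,b^\sharp(\eta)\,\frac{d\eta}{w_1}.
\end{equation}
The integral is $O(w_1^{-1/2}\|b^\sharp\|_{L^2})$, so the $L^2(\sigma)$ norm of the right side is $O(\ep^{1/5}\|b^\sharp\|_{L^2})$. Now approximate $K$ in operator norm by finite rank operators with range in $C_c^\infty$, and use (a).

(c) Write $Ky=\nu Py+Ky^\perp$. The coefficients of $Py$ satisfy $b^\sharp\ls1+\ep\|j\|^\sharp$. In \eqref{eq:beamerr}, the first part contributes $O(\ep^{1-5a}|\log\ep|^{1/2})$ in $L^2(\sigma)$, and the second $O(\ep^{1/5+1/2})$.

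Next split $y^\perp$ according to whether $\|j\|\ge A^2$. On the first set $\|y^\perp\|\ls\ep\|j\|$, and (b) applies to $\ep^{-1/2}y^\perp$. On the second set $\|y^\perp\|\ls\ep A^2$, and the last bound in (a) gives $O(\ep^{5/8-3a})$.
\end{proof}

\begin{prop}[Albedo relation]\label{prop:albedo}
The averaged traces can be written as
\[
Y_\pm=U_\pm+e_\pm,\qquad U_\pm=m_\ep+\ep^{1/2}f_{\ep,\pm},
\]
where $f_{\ep,\pm}$ are bounded in $L^2(\sigma)$ and supported in $\HH_\ep$, and
\begin{equation}\label{eq:albedo}
\|e_\pm\|_{L^1(\sigma)}\ls\ep^{5/4},\qquad\|f_{\ep,+}-\cR f_{\ep,-}\|_\sigma\to0 .
\end{equation}
If $f_\ep\rightharpoonup f$, then $f_{\ep,\pm}\rightharpoonup f_\pm$. Moreover, $f_{\ep,-}+4\ep^{1/2}\cB_-\cC j$ is precompact in $L^2(\sigma)$.
\end{prop}

\begin{proof}
\emph{Step 1: velocities in $\HH_\ep$.} Integrate $e^{-\nu s}y$ along the segments. The term $\ep^2\partial_ty$ is integrated by parts against $\chi$ and contributes $O(\ep)$, since $|y|\le1/\ep$. The endpoint $s=\ep^{-a}$ contributes an exponentially small amount. Thus
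\[
Y_\pm=\cB_\pm(\nu y\pm\ep\Tr y)+O(\ep)\quad\text{uniformly on }\HH_\ep .
\]
By Lemma~\ref{lem:pointwise}(c),
\[
\nu y+\ep\Tr y=Ky+\ep N,\qquad\nu y-\ep\Tr y=Ky-4\ep\cC j+\ep N'',
\]
where $N$ and $N''$ are remainders. For any remainder, Lemma~\ref{lem:beam}(a) gives
\[
\|\cB_\pm(\ep N_1)\|_\sigma\ls\ep^{5/8-4a}=o(\ep^{1/2}),\qquad\|\cB_\pm(\ep N_2)\|_{L^1(\sigma)}\ls\ep^2 .
\]
Here we used that $\nu\ls\ep^{-a}$ on $\HH_\ep$. We put the terms containing $N_2$ into $e_\pm$. Up to exponentially small terms, $\cB^0_\pm Ky=m_\ep+\ep^{1/2}\cT_\pm f_\ep$ on $\HH_\ep$. Lemma~\ref{lem:beam}(c) then gives, on $\HH_\ep$ and in the norm of $L^2(\sigma)$,
\begin{equation}\label{eq:fpm}
f_{\ep,+}=\cT_+f_\ep+o(1),\qquad f_{\ep,-}=\cT_-f_\ep-4\ep^{1/2}\cB_-\cC j+o(1).
\end{equation}
The last term containing $j$ is bounded, by Lemma~\ref{lem:beam}(a) and $\|\cC j\|_{1/\nu}\le\|j\|$.

\emph{Step 2: the other velocities.} Outside $\HH_\ep$ we set $e_\pm=Y_\pm-m_\ep$. The part $m_\ep$ is $O(\ep^{3/2})$ in $L^1(\sigma)$. Since $|y|\le1/\ep$, the sets $\{w_1<\ep^{9/8}\}$ and $\{|w|>\ep^{-a}\}$ contribute $O(\ep^{5/4})$.

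For the remaining velocities, let $\vartheta$ be odd and piecewise linear, equal to $1$ on $[\ep^{9/8},\ep^{3/4}]$ and to $0$ beyond $2\ep^{3/4}$. Let $\ell=\ep^{7/4}$. Apply Green's formula to $\sqrt{1+y^2}$ with the test function $\vartheta(v\cdot n)(1-d/\ell)_+$. The two traces appear with the same sign. The terms at $t=0$ and $t=T$ are $O(\ep\ell^{1/2})$.

The transport derivative of the test function is bounded by a multiple of
\[
\Theta=|v|^2|\vartheta'|+|\vartheta\,v\cdot n|/\ell,\qquad\text{where}\quad\av{\varpi\Theta}\ls\ep^{-1/4},\quad\|\Theta\|\ls\ep^{-5/8}.
\]
By Lemma~\ref{lem:pointwise}(a) and (d), it contributes at most $C(\ep^{-1/4}\ell+\ep^{1-5/8}\ell^{1/2})\ls\ep^{5/4}$. Since $\|\vartheta(v\cdot n)\|_\nu\ls\ep^{3/8}$, the source $\Tr y=2\cC j+N'$ contributes at most $C\ep^{3/8}(\ell^{1/2}+\ell+\ep)+C\ep^2\ls\ep^{5/4}$. This proves the bound on $e_\pm$.

\emph{Step 3: identification.} Take a subsequence along which $f_\ep\rightharpoonup f$. Pass to the limit in \eqref{eq:avg}, with test functions that need not vanish at $\eta=0$. This shows that $f_{\ep,\pm}\rightharpoonup f_\pm$, and $f_+=\cR f_-$ because $f\in\cS$. By \eqref{eq:fpm} and the compactness of $\cT_+$, the convergence of $f_{\ep,+}$ is strong. The convergence of $\cR f_{\ep,-}$ is strong because $\cR$ is compact. This proves \eqref{eq:albedo}. The last assertion follows from \eqref{eq:fpm}.
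\end{proof}

\subsection{Flux and entropy production at the wall}
For a mode $\xi$, let $\Lambda_\xi$ denote $\Lambda_u$ or $\Lambda_\theta$ as appropriate.

\begin{prop}[Boundary condition]\label{prop:BC}
{\rm(a)} If $\Lambda_\xi=\infty$, then $(\xi,m)_\sigma=0$.

\noindent{\rm(b)} If $\Lambda_\xi<\infty$, then $(\sqrt{2\pi}\,\ep)^{-1}(\xi,Y_+-Y_-)_\sigma\to\Lambda_\xi(\xi,m)_\sigma$.

\noindent{\rm(c)} If $\chi\ge0$ and $\int_0^T\!\int_\Sigma\chi=1$, then
\[
\liminf\Big(\iint_{\Omega_\ep}\chi(t,x')\|j\|^2+\frac1{\sqrt{2\pi}\,\ep^3}\int_0^T\!\!\int_\Sigma\chi\,\cI(G)\Big)\ge\frac1{1+\delta}\sum_{\Lambda_\xi<\infty}\Lambda_\xi(\xi,m)_\sigma^2 .
\]
\end{prop}

\begin{proof}
Call a family of functions on $(\HH,\sigma)$ or on $(\HH^2,\pi_\ep)$ \emph{tame} if it is $O(\ep^{-1/8})$ in $L^\infty$ up to an error $o(\ep^{1/2})$ in $L^2$. Call it \emph{small} if it is $O(\ep^{1/2})$ in $L^2$ and $O(\ep^{5/4})$ in $L^1$. The inner product of a tame family and a small family is $o(\ep)$.

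Bounded families in $\cN$ are tame, and so is $\ep^{1/2}$ times a precompact family. The operators $\cW_\ep$ preserve tameness. If $\Lambda_\xi<\infty$, then $\alpha^\xi\ls\ep$. Since $\cR$ is compact, Proposition~\ref{prop:friction} then shows that $\xi+\cR^*\Phi$ and $f^\xi_\pm$ are tame, and that $\Phi$ and $\Pi^\perp f_+^\xi$ are $O(\ep^{1/2})$ in $L^2(\sigma)$.

(a) By \eqref{eq:wall} and Jensen's inequality,
\[
\E(Y_+(W)-Y_-(W'))^2\ls\ep,\qquad\|Y_--\cW Y_+\|_{L^1(\sigma)}\ls\ep^2 .
\]
So $\Gamma=m_\ep(W)-m_\ep(W')$ is the sum of a term that is $O(\ep^{1/2})$ in $L^2$ and a term that is $O(\ep^{5/4})$ in $L^1$. Testing $\Gamma$ against its bounded part gives $\E\Gamma^2\ls\ep$. By (A2),
\[
\E\Gamma^2=2\sum_\xi\alpha^\xi(\xi,m_\ep)_\sigma^2 .
\]
As $\alpha^\xi\asymp\lambda^\xi$, this proves (a). It also shows that $U_--\cW U_+$ and $e_+(W)-e_-(W')$ are small.

(b) We have $(\xi,e_\pm)_\sigma=o(\ep)$, because $e_\pm=O(1/\ep)$ in $L^2$ and $\xi$ has Gaussian or exponential tails. Apply \eqref{eq:dual} to $U$. The last term is $o(\ep)$, being the product of a tame family and a small one. The middle term is $O(\ep^{1/2})\,o(\ep^{1/2})$ by \eqref{eq:albedo}. Hence
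\begin{equation}\label{eq:flux}
(\xi,Y_+-Y_-)_\sigma=(\xi,U_+-U_-)_\sigma+o(\ep)=\lambda^\xi(\xi,m)_\sigma+o(\ep).
\end{equation}

(c) We may assume that $f_\ep\rightharpoonup f$. We first prove that
\begin{equation}\label{eq:layer}
\iint_{\Omega_\ep}\chi\|j\|^2\ge\frac{\|f_{\ep,-}\|_\sigma^2-\|\cR f_{\ep,-}\|_\sigma^2}{2\sqrt{2\pi}}-o(1).
\end{equation}
Let $b_\ep=f_{\ep,-}-f_-\1_{\HH_\ep}$, so that $b_\ep\rightharpoonup0$. Define $\psi(x,v)$ to be $b_\ep(w)e^{-\nu s}$ at the points $(X_-,O(x)w)$ of the segments, and zero elsewhere. By the change of variables in Lemma~\ref{lem:beam},
\[
\frac1\ep\iint_{\Omega_\ep}\chi\av{\psi Z}=\frac1{\sqrt{2\pi}}(b_\ep,\cB_-Z)_\sigma+o(1)\qquad\text{whenever }\ \frac1\ep\iint_{\Omega_\ep}\|Z\|_{1/\nu}^2\ls1 .
\]
Fix $\phi\in C_c^\infty([0,\infty)\times\R^3)$, evaluated at $(\eta,O(x')^Tv)$. We compute $(b_\ep,\cB_-Z)_\sigma$ in three cases.
\begin{itemize}
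\item For $Z=K\psi$ or $K\phi$, the family $\cB_-Z$ is precompact, by Lemma~\ref{lem:beam}(b) and the compactness of $\cT_-$. For $Z=\nu\phi$ it converges strongly. In all these cases the product tends to zero.
\item For $Z=\nu\psi$, the product is $\frac12\|b_\ep\|_\sigma^2+o(1)$.
\item For $Z=-4\ep^{1/2}\cC j$, the product is $\|b_\ep\|_\sigma^2+o(1)$, by the last assertion of Proposition~\ref{prop:albedo}.
\end{itemize}
Expanding $\|j-\frac12\ep^{-1/2}[\phi+\psi]\|^2\ge0$ gives
\[
\|j\|^2\ge\ep^{-1/2}\avv{j[\phi]}-4\ep^{-1/2}\av{\psi\,\cC j}-\ep^{-1}\av{(\phi+\psi)L(\phi+\psi)} .
\]
We integrate against $\chi$, and use Lemma~\ref{lem:profile} for the first term. This gives
\[
\iint_{\Omega_\ep}\chi\|j\|^2\ge\int_0^\infty\big(2\av{fL\phi}-\av{\phi L\phi}\big)d\eta+\frac{\|b_\ep\|_\sigma^2}{2\sqrt{2\pi}}-o(1).
\]
Let $\phi$ approach $f^\perp$ in $L^2(d\eta;L^2(\nu M))$. Then \eqref{eq:layer} follows from \eqref{eq:hsenergy}, since $\|f_{\ep,-}\|_\sigma^2=\|f_-\|_\sigma^2+\|b_\ep\|_\sigma^2+o(1)$ and $\cR b_\ep\to0$.

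Because $\cR$ fixes $\cN$ and preserves $\cN^\perp$, the numerator in \eqref{eq:layer} equals $\ep^{-1}(\|U_-\|_\sigma^2-\|\cR U_-\|_\sigma^2)$. By \eqref{eq:hineq} and Jensen's inequality, the quantity in (c) is therefore at least
\[
\frac{\E(Y_+(W)-Y_-(W'))^2+\|U_-\|_\sigma^2-\|\cR U_-\|_\sigma^2}{2(1+\delta)\sqrt{2\pi}\,\ep}-o(1).
\]
Let $V=\sum_{\Lambda_\xi<\infty}(\xi,m)_\sigma f^\xi$, which is tame. The last numerator is a nonnegative quadratic form, and $e_+(W)-e_-(W')$ is small. Polarizing against $V$, we bound the numerator from below by $2\cQ(U,V)-\cQ(V,V)-o(\ep)$.

In \eqref{eq:Q}, write
\[
(f_+^\xi,U_+-\cR U_-)_\sigma=(\xi,U_+-U_-)_\sigma+(\Pi^\perp f_+^\xi,U_+-\cR U_-)_\sigma .
\]
Then \eqref{eq:albedo} and \eqref{eq:flux} give $\cQ(U,f^\xi)=2\lambda^\xi(\xi,m)_\sigma+o(\ep)$. So the numerator is at least $2\sum_{\Lambda_\xi<\infty}\lambda^\xi(\xi,m)_\sigma^2-o(\ep)$, which proves (c).
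\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
A diagonal argument reduces the proof to a fixed $T$. The convergence, the regularity of $g$ and its initial value were obtained in Section~\ref{sec:interior}.

At the wall, in the frame $O$, we have
\[
g=\text{const}+u_2w_2+u_3w_3+\sqrt2\,\theta\,\xi_\theta ,
\]
and the same holds for $\zeta$. Since $\chi$ is arbitrary, Proposition~\ref{prop:BC}(a) gives the Dirichlet conditions. This completes the proof of (a).

For (b), integrate \eqref{eq:moment} in time and use Lemma~\ref{lem:moments}(c). With a partition of unity, the boundary term becomes a finite sum of terms $(\sqrt{2\pi}\,\ep)^{-1}(\xi,Y_+-Y_-)_\sigma$. In each of them, $\chi$ is a localized coefficient of $\zeta$. The term with $\xi=1$ is $O(\ep)$ by \eqref{eq:wall}. Modes with $\Lambda_\xi=\infty$ do not occur. By Proposition~\ref{prop:BC}(b), the sum converges to $\int_0^T\!\int_{\partial\Omega}(\Lambda_uu\cdot\tilde u+2\Lambda_\theta\theta\tilde\theta)$. This is \eqref{eq:weak}.

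For (c), divide \eqref{eq:entropy} by $\ep^2$. By \eqref{eq:hineq} and Lemma~\ref{lem:moments}(b), the lower limit of the first term is at least $(g(t),g(t))/(2(1+\delta))$. On $\{d>d_1\}$ we use weak lower semicontinuity and \eqref{eq:bulk}, and then let $d_1\to0$.

On $\Omega_\ep$ and on the wall we apply Proposition~\ref{prop:BC}(c), after normalization, to finitely many functions $\chi_k\ge0$ supported in $(0,t)\times\partial\Omega$ with $\sum\chi_k\le1$. Let their supports shrink while $\sum\chi_k\to1$ almost everywhere. The sum of the lower bounds converges to
\[
\frac1{1+\delta}\int_0^t\!\!\int_{\partial\Omega}\big(\Lambda_u|u|^2+2\Lambda_\theta\theta^2\big).
\]
Since $g$ does not depend on $\delta$, we may let $\delta\to0$. \qed

\section{Examples}\label{sec:examples}

By \eqref{eq:compare}, the half-space correction is negligible whenever $\|\Pi^\perp\cW\xi\|_\sigma^2=o(\alpha^\xi)$. This gives explicit coefficients for the standard models.

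\subsection{Maxwell's law}
Here $\cW f=(1-\alpha)f+\alpha\int f\,d\sigma$, so $\lambda^u=\lambda^\theta=\alpha$. Thus $\Lambda_u=\Lambda_\theta=\lim\alpha/(\sqrt{2\pi}\,\ep)$, in agreement with \cite{MSR,SR}.

\subsection{The Cercignani--Lampis law}
This law \cite{CL} has parameters $\alpha_n\in[0,1]$ and $\alpha_t\in[0,2]$. The functions $w_2$, $w_1^2-2$ and $w_2^2+w_3^2-2$ are eigenfunctions of $\cW$, with eigenvalues $1-\alpha_t$, $1-\alpha_n$ and $(1-\alpha_t)^2$. Hence $\lambda^u=\alpha_t$. Also $\lambda^\theta=\alpha^\theta+O((\alpha^\theta)^2)$, where $\alpha^\theta=\frac12(\alpha_n+\alpha_t(2-\alpha_t))$. Therefore
\[
\Lambda_u=\lim\frac{\alpha_t}{\sqrt{2\pi}\,\ep},\qquad\Lambda_\theta=\lim\frac{\alpha_n+\alpha_t(2-\alpha_t)}{2\sqrt{2\pi}\,\ep}.
\]
For instance, $\alpha_n=1$ and $\alpha_t=o(\ep)$ give an isothermal wall along which the fluid slips freely.

\subsection{Elastic walls}
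Suppose that $|W'|=|W|$. This covers bounce-back reflection, and the isotropic kernels that model specular reflection on a microscopically corrugated surface. Then $\lambda^\theta=0$, and the wall is insulating. The no-slip condition is obtained as soon as $\E|W_{\rm tan}-W'_{\rm tan}|^2/\ep\to\infty$, although the wall exchanges no energy with the gas.

\subsection{Small deterministic deflections}
Let $X$ be a smooth, compactly supported, $O(2)$-equivariant vector field on $\HH$ whose flow preserves $\sigma$. Let $W'$ be the image of $W$ under this flow at time $\sqrt\ep$. Then $\cW\xi=\xi-\sqrt\ep\,X\xi+O(\ep)$ and $\cW^*\xi=\xi+\sqrt\ep\,X\xi+O(\ep)$. The formula for $\lambda$ in the proof of Proposition~\ref{prop:friction} gives
\[
\sqrt{2\pi}\,\Lambda_\xi=\tfrac12\|X\xi\|_\sigma^2+\big(X\xi,(I-\cR\Pi^\perp)^{-1}\cR\Pi^\perp X\xi\big)_\sigma .
\]
Here the albedo operator remains in the limiting formula. It is the operator that the method of \cite{LLS} approximates.

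\appendix

\section{Existence of Solutions}\label{app}

The proof of Theorem~\ref{thm:main} does not use this appendix. For Maxwell's law the result is due to Mischler \cite{Mis}, and we adapt his use of the wall entropy.

\begin{prop}
For every $\ep>0$, every wall law and every $G^0\ge0$ with $\int_\Omega\av{h(G^0)}<\infty$, there is a solution in the sense of Section~\ref{sec:setting}.
\end{prop}

\begin{proof}
Following \cite{DL}, restrict the collision kernel to the set where $|v|^2+|v_*|^2\le k$ and $|(v-v_*)\cdot\omega|\ge1/k$. Divide the collision term by $1+\av G/k$, and truncate $G^0$ to $[1/k,k]$. Impose the boundary condition
\[
G^k_-=(1-k^{-1})\cW G^k_++k^{-1}.
\]
The boundary operator is a strict contraction, and the collision term is Lipschitz in $L^1$. So there is a global solution $G^k$, bounded above and below on bounded time intervals. It satisfies the entropy identity. By convexity, the wall term in this identity is at least
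\[
(1-k^{-1})\,\cI_k+k^{-1}\!\int h(G_+^k)\,d\sigma,\qquad\cI_k=\E\,h\big(G^k_+(W)\,|\,\cW G^k_+(W')\big).
\]
Hence $\cI_k$ is bounded in $L^1$. Since $h$ is superlinear, $G^k_--\cW G^k_+=(1-\cW G^k_+)/k\to0$ in $L^1$.

We now use the stability theorem of \cite{DL} together with the trace theory of \cite{Mis}. These results are local and do not involve the boundary condition. They state that a subsequence converges weakly in $L^1$, at each time, to a function $G$ satisfying (i). The entropy and the entropy production are lower semicontinuous along this subsequence. The trace of $G$ is finite almost everywhere, and it is the increasing limit as $l\to\infty$ of the weak-$*$ limits of $\min(G^k_\pm,l)$.

The function $h(b|c)$ is jointly convex, and it decreases when both arguments are truncated at $l$. Weak lower semicontinuity and Fatou's lemma therefore give (iii).

For (ii), choose a bounded, concave, nondecreasing $\beta_l$ with $\min(z,l)\le\beta_l(z)\le z$ and $|z\beta_l''|\le1/l$. By the second inequality in \eqref{eq:hineq},
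\[
\|\beta_l(\cW G_+^k)-\cW\beta_l(G_+^k)\|_{L^1(\sigma)}\le\cI_k/l .
\]
The operator $\cW$ is weak-$*$ continuous. Letting first $k\to\infty$ and then $l\to\infty$, we obtain $G_-=\cW G_+$ by monotone convergence.
\end{proof}

\end{document}
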